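\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{conj}[theorem]{Conjecture}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\jj}{\mathbf{j}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\n}[1]{\left\Vert #1\right\Vert}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}

\title[Navigating LPS graphs and golden gates]{Navigating LPS graphs and golden gates within twice the optimal length}
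\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 11Y16; Secondary: 05C48, 11E20, 11N36, 81P68}
\keywords{Ramanujan graphs, golden gates, strong approximation, navigation, quaternions}

\begin{document}

\begin{abstract}
We give a probabilistic polynomial time algorithm that joins almost every pair of vertices of a Lubotzky--Phillips--Sarnak graph $X^{p,q}$ by a path of length $(2+o(1))\log_p|X^{p,q}|$. The same method approximates most elements of $\PU(2)$ within $\epsilon$ by words of length $(6+o(1))\log_p(1/\epsilon)$ in the LPS gates. The best previous constants were $7/3$ and $7$, and they rest on heuristics. Our results are unconditional and use no factoring oracle. Under a uniform conjecture of Bateman--Horn type, we reduce the constants further to $11/6$ and $11/2$.

The main step replaces the usual decomposition into several diagonal factors by a single diagonal problem with a larger modulus.
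\end{abstract}
\maketitle

\section{Introduction}

Fix a prime $p\equiv1\pmod4$, on which all constants may depend. Let $\HH$ be Hamilton's quaternions with norm $\N(v)=v\bar v=|v|^2$, and let $\OO=\Z[\ii,\jj,\kk]$. The set
\[
S=\{s\in\OO:\N(s)=p,\ s\equiv1\bmod 2,\ \re s>0\}
\]
has $p+1$ elements. Lubotzky, Phillips and Sarnak used it in two ways \cite{LPS86,LPS88}.

For a prime $q\equiv1\pmod 4$ other than $p$, we have $\OO/q\OO\cong M_2(\F_q)$, and $X^{p,q}$ is the Cayley graph of the subgroup of $\mathrm{PGL}_2(\F_q)$ generated by $S$. For large $q$, this subgroup contains $\mathrm{PSL}_2(\F_q)$, so $\log_p|X^{p,q}|=3\log_pq+O(1)$. The set $S$ also generates a dense subgroup of $\PU(2)=\HH^\times/\R^\times$. Here it is an example of Sarnak's \emph{golden gates} \cite{Sarnak}, and for $p=5$ it is the $V$-basis of quantum computing. We give $\PU(2)$ the Haar probability measure and the distance $\min|x\pm y|$, where $x,y$ are unit representatives.

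Counting words shows that a typical vertex of $X^{p,q}$ is at distance at least $(3+o(1))\log_pq$ from the identity. This is the true typical distance \cite{LP,SardariDiam}. The diameter is at most $6\log_pq+O(1)$ by \cite{LPS88}, and it is expected to be $(4+o(1))\log_pq$. The picture in $\PU(2)$ is the same with $1/\epsilon$ in place of $q$.

These upper bounds are spectral, and give no quick way to find the words. Finding them in time polynomial in $\log q$ or $\log(1/\epsilon)$ is the \emph{navigation problem}, see \cite{Sarnak}, \cite{PS} and \cite[Problem 1]{AIM}. The shortest length reached so far for typical targets is $(7+o(1))\log_pq$, by a heuristic algorithm of Carvalho Pinto and Petit \cite{CP}. We reduce $7$ to $6$, and we do so without any unproved assumption.

\begin{theorem}\label{thm:graph}
There are a constant $C$ and a probabilistic algorithm with the following properties. Given $q$, an integer $0\le r\le4\log_pq$ and a vertex $x$ of $X^{p,q}$, it runs in expected time at most $(\log q)^C$. It either reports failure or returns a path from the identity to $x$ of length at most
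\[
6\log_pq+r+C.
\]
For all but at most $(\log q)^Cp^{-r}|X^{p,q}|$ vertices $x$, the probability of failure is at most $1/2$.
\end{theorem}

\begin{theorem}\label{thm:gates}
There are a constant $C$ and a probabilistic algorithm with the following properties. Given $0<\epsilon<1/10$, an integer $0\le r\le4\log_p(1/\epsilon)$ and $x\in\PU(2)$, it runs in expected time at most $(\log(1/\epsilon))^C$. It either reports failure or returns a word in $S$ that is within $\epsilon$ of $x$ and has length at most
\[
6\log_p(1/\epsilon)+r+C.
\]
For all $x$ outside a set of measure $(\log(1/\epsilon))^Cp^{-r}$, the probability of failure is at most $1/2$.
\end{theorem}

Taking $r$ to be a large multiple of $\log\log q$, we join almost all pairs of vertices by paths of length $2\log_p|X^{p,q}|+O(\log\log q)$. Taking $r=3\log_pq+O(\log\log q)$, we join \emph{every} pair by a path of length $3\log_p|X^{p,q}|+O(\log\log q)$. Likewise, every element of $\PU(2)$ can be approximated with $(9+o(1))\log_p(1/\epsilon)$ gates, by applying Theorem~\ref{thm:gates} to a random point near it.

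The method can pass below the spectral constant $6$ if we assume the following uniform lower bound of Bateman--Horn type.

\begin{conj}\label{conj:BH}
For every $A$, there is $C$ such that the following holds for $Z\ge C$. Let $P\in\Z[y]$ be irreducible of degree $1$ or $2$, with coefficients at most $Z^A$ in absolute value, and suppose that no prime divides all its values. Then $|P(y)|$ is prime for at least $Z/(\log Z)^C$ integers $1\le y\le Z$.
\end{conj}

\begin{theorem}\label{thm:conditional}
If Conjecture~\ref{conj:BH} is true, then Theorems~\ref{thm:graph} and~\ref{thm:gates} hold with $11/2$ in place of $6$.
\end{theorem}

We now discuss earlier work. A path in $X^{p,q}$ amounts to a lift of a residue class to a quaternion whose norm is a power of $p$. For lifts from $\SL_n(\Z/q\Z)$ to $\SL_n(\Z)$, Kamber and Varj\'u \cite{KV} showed that the worst case norm is $q^{2+o(1)}$, and they point to the LPS graphs as the quaternionic form of their problem. Their lifts are explicit. For $n=2$, where the construction is Sarnak's, they exceed the counting bound by a factor $4/3$ in the exponent. The construction adds multiples of one row to another, so it relies on unipotent elements, and $\HH^\times$ has none.

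The known substitute works only for diagonal targets. It was introduced for graphs by Petit, Lauter and Quisquater \cite{PLQ}, and brought to the optimal constant $3$ by Ross and Selinger \cite{RS} for gates and in \cite{CP,SardariComp} for graphs. Writing a general target in terms of three diagonal ones gives the constant $9$ \cite{RS,PS,SardariComp}. In \cite{CP}, the middle factor is replaced by a cheaper one, which gives $3+1+3=7$. This was carried over to $\PU(2)$ by Stier \cite{Stier} and by Kliuchnikov, Lauter, Minko, Paetznick and Petit \cite{KLMPP}.

All these analyses assume that certain sparse sequences contain their fair share of primes or of sums of two squares. Morisaki, Sano and Akibue \cite{MSA} find optimal Clifford$+T$ words without such assumptions, but their running time for typical targets is about $\epsilon^{-1/2}$. For the related path problem for quaternion ideals, there is the heuristic algorithm of Kohel, Lauter, Petit and Tignol \cite{KLPT}, and Wesolowski's version of it under the generalized Riemann hypothesis \cite{W}.

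We treat only the LPS gates. The Clifford$+T$ gates would require working over $\Z[\sqrt2]$, which we have not done. The exponent $C$ that our proof gives for the running time is very large.

\subsection{Proof outlines}\label{sec:outline}

We handle the two settings together. In the \emph{finite case}, $G\cong\SL_2(\F_q)$ is the group of norm one elements of $\OO/q\OO$. In the \emph{real case}, $G$ is the group of norm one elements of $\HH$, and we put $q=\lceil10/\epsilon\rceil$. A \emph{$T$-lift} of $x\in G$ is an element $\gamma\in\OO$ with $\N(\gamma)=T^2$ and
\[
\gamma\equiv Tx\bmod q\quad\text{(finite case)},\qquad|\gamma/T-x|\le10/q\quad\text{(real case)}.
\]
An algorithm is \emph{efficient} if its expected running time is $(\log q)^{O(1)}$. By expansion, it is enough to succeed with a small probability, and Theorems~\ref{thm:graph} and~\ref{thm:gates} reduce to the following.

\begin{prop}\label{prop:main}
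Let $T$ be the least power of $p$ with $T\ge q^3$. For large $q$, there is an efficient algorithm that finds a $T$-lift of a uniformly random $x\in G$ with probability at least $(\log q)^{-O(1)}$.
\end{prop}

We explain the idea in the finite case. To lift a class in $\Z[\ii]/Q\Z[\ii]$, the diagonal algorithm picks $w\in\Z[\ii]$ in this class with $\N(w)\equiv T^2\bmod Q^2$. It then tries to solve $\N(w')=(T^2-\N(w))/Q^2$ with $w'\in\Z[\ii]\jj$, and returns $w+Qw'$. The possible $w$ form a coset of a lattice of covolume $Q^3$, so one needs $T^2\approx Q^3$.

Let $x\in G$ be arbitrary, and let $t\in G$ be diagonal. The lattice
\[
\{(a,b)\in\OO^2:at\equiv xb\bmod q\}
\]
has rank $8$ and covolume $q^4$, so it has vectors with $\N(a),\N(b)\ll q$. All its vectors satisfy $\N(a)\equiv\N(b)\bmod q$. Hence we expect a short vector with $\N(a)=\N(b)=f\approx q$. The map $v\mapsto avb^{-1}$ is then an \emph{isometry} that takes $t$ to $x$ modulo $q$, so it costs nothing in norm. It has a denominator $f$, but the image of $v$ is integral as soon as $v$ satisfies one linear congruence modulo $f$. A diagonal element can satisfy this congruence. Thus one diagonal problem with modulus $Q=qf\approx q^2$ suffices, and $T^2\approx q^6$.

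Imposing a divisibility condition on a quaternion through a diagonal congruence is an idea from \cite{KLPT}. The new point is the choice of two elements of equal norm.

It remains to prove that the equation for $w'$ is solvable often enough. We do not know how to do this for the planes $\Z[\ii]$ and $\Z[\ii]\jj$, so we let the planes vary in a small family. A \emph{frame of determinant $D$} is a pair $(\Pi,\Pi')$ of mutually orthogonal rank $2$ sublattices of $\OO$, each with Gram determinant $D$.

\begin{prop}\label{prop:frames}
There is an absolute constant $B\ge1$ such that the following holds for large $X$. Let $T,Q$ be coprime odd positive integers with $4Q^2X<T^2\le X^4$. Then for $\gg X/(\log X)^2$ primes $M\in(X/2,X]$, there are a frame $(\Pi,\Pi')$ of determinant at most $(\log X)^B$ and $w\in\Pi$, $w'\in\Pi'$ with
\[
\N(w)=T^2-4Q^2M,\qquad\N(w')=M.
\]
\end{prop}

We prove this by making $T^2-4Q^2M$ an almost prime, and only afterwards choosing a small quadratic field in which $M$ and all its prime factors split. We then run the algorithm backwards from these solutions, and count the inputs that lead to them.

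\subsection{Organisation of the paper}

Section~\ref{sec:words} deduces Theorems~\ref{thm:graph} and~\ref{thm:gates} from Proposition~\ref{prop:main}. Section~\ref{sec:frames} proves Proposition~\ref{prop:frames}. The finite and real cases of Proposition~\ref{prop:main} occupy Sections~\ref{sec:finite} and~\ref{sec:real}. We prove Theorem~\ref{thm:conditional} in Section~\ref{sec:conditional}, the only place where Conjecture~\ref{conj:BH} is used.

\subsection{Notation}

We write $L=\log q$, and assume that $q$ is large, as the theorems are otherwise vacuous for large $C$. For quaternions, $\ip{u,v}=\re(u\bar v)$, and $u\times v=(uv-vu)/2$ is the cross product of the imaginary parts. Real inputs are given through rational approximations. Primality testing, square roots modulo primes and lattice reduction are efficient, and we use them freely.

\section{Turning Lifts into Words}\label{sec:words}

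Theorems~\ref{thm:graph} and~\ref{thm:gates} follow from Proposition~\ref{prop:main} and the next lemma. Expansion is used in a similar way in \cite{SardariComp}.

\begin{lemma}\label{lem:amplify}
Let $T\le q^{O(1)}$ be a power of $p$. Suppose that an efficient algorithm either fails or returns a $T$-lift of its input, and that it succeeds with probability at least $\sigma=L^{-O(1)}$ on a uniformly random input. Then Theorem~\ref{thm:graph} (in the finite case) or Theorem~\ref{thm:gates} (in the real case) holds with the length bound $2\log_pT+r+C$.
\end{lemma}

We need two results of Lubotzky, Phillips and Sarnak. First, every $\gamma\in\OO$ of norm $p^m$ is uniquely of the form $\eta p^lg$, where $\eta$ is one of the $8$ units and $g$ is a reduced word in $S$ of length $m-2l$ \cite[Lemma 3.1]{LPS88}. The letters of $g$ are found one at a time by trial division.

Second, the sum of the translations by the elements of $S$ has all its non-trivial eigenvalues in $[-2\sqrt p,2\sqrt p]$, both on $X^{p,q}$ \cite{LPS88} and on $\PU(2)$ \cite{LPS86}. For even $r$, the reduced words of length $r$ define elements of $\overline G=G/\{\pm1\}$. Let $A_r\phi(x)$ be the average of $\phi(xg^{-1})$ over these words $g$. The usual bound for spherical functions on the $(p+1)$-regular tree gives
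\begin{equation}\label{eq:gap}
\n{A_r\phi-\textstyle\int\phi}_2\le(r+1)p^{-r/2}\n{\phi}_2\qquad(\phi\in L^2(\overline G)).
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:amplify}]
We may assume that $r$ is even. Spending one letter if $X^{p,q}$ is bipartite, we may also assume that $x\in\overline G$.

Choose a random unit $\eta$ and run the given algorithm on $\eta x$. Accept if it returns a lift of the form $\pm\eta p^lg$. In that case, $g$ has length at most $2\log_pT$, and it represents $x$, or is within $10/q\le\epsilon$ of $x$. Let $\phi(x)$ be the probability of acceptance. For random $x$, the element $\eta x$ is uniform and independent of $\pm\eta$, so $\int\phi\ge\sigma/4$.

Now apply this procedure to $xg_0^{-1}$, where $g_0$ is a random reduced word of length $r$, and append $g_0$ to the result. This succeeds with probability $A_r\phi(x)$. By \eqref{eq:gap} and Chebyshev's inequality, $A_r\phi\ge\sigma/8$ outside a set of measure $64\sigma^{-2}(r+1)^2p^{-r}$. It remains to repeat $\lceil8/\sigma\rceil$ times.
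\end{proof}

\section{Finding Orthogonal Planes}\label{sec:frames}

We deduce Proposition~\ref{prop:frames} from three lemmata, which are proved afterwards. Let $X,T,Q$ be as in the proposition. All constants in this section are absolute.

\begin{lemma}\label{lem:sieve}
There is $0<\delta<1/2$ such that for $\gg X/(\log X)^2$ primes $M\in(X/2,X]$ with $M\equiv1\pmod4$, the number $T^2-4Q^2M$ has no prime factor below $X^\delta$.
\end{lemma}

Put $r_0=5/\delta$, $B=44/\delta$ and $Y=(\log X)^B$. Let $\PP$ be the set of primes $D\le Y$ with $D\equiv1\pmod4$. An odd square-free integer $1<m\le X^5$ is \emph{exceptional} if
\[
\Big|\sum_{D\in\PP}\leg Dm\Big|\ge2^{-r_0}|\PP|.
\]

\begin{lemma}\label{lem:exceptional}
There are at most $2X^{\delta/2}$ exceptional integers.
\end{lemma}

\begin{lemma}\label{lem:embedding}
Let $n,M$ be positive integers and let $D$ be a prime, all congruent to $1$ modulo $4$. Suppose that $\leg{-D}\ell=1$ for every prime $\ell\mid nM$. Then there is a frame $(\Pi,\Pi')$ of determinant $D$ such that $\Pi$ contains an element of norm $n$ and $\Pi'$ contains an element of norm $M$.
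\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:frames}]
Let $M$ be as in Lemma~\ref{lem:sieve}, and put $n=T^2-4Q^2M$. Then $n>0$ and $n\equiv1\pmod4$. The prime factors of $nM\le X^5$ are at least $X^\delta$, so there are at most $r_0$ of them.

We discard $M$ if $nM$ has an exceptional divisor $m$. Such an $m$ is at least $X^\delta$ and has at most $r_0$ prime factors. As $\gcd(T,2Q)=1$, the polynomial $y(T^2-4Q^2y)$ has at most $2^{r_0}$ roots modulo $m$. So each $m$ removes $O(X/m+1)=O(X^{1-\delta})$ values of $M$. By Lemma~\ref{lem:exceptional}, we discard only $O(X^{1-\delta/2})$ values.

For any remaining $M$, expanding the product gives
\[
\sum_{D\in\PP}\prod_{\ell\mid nM}\Big(1+\leg{-1}\ell\leg D\ell\Big)\ge|\PP|-(2^{r_0}-1)2^{-r_0}|\PP|>0.
\]
No $D\in\PP$ divides $nM$, because $Y<X^\delta$. Hence some $D\in\PP$ satisfies the hypothesis of Lemma~\ref{lem:embedding}.
\end{proof}

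\subsection{Two applications of the sieve}

The first argument goes back to R\'enyi, and the second is a variant of Linnik's treatment of the least quadratic non-residue.

\begin{proof}[Proof of Lemma~\ref{lem:sieve}]
We sift the numbers $T^2-4Q^2M$, where $M\equiv1\pmod4$ runs over the primes in $(X/2,X]$. A prime $\ell<X^{1/2}$ that divides $2TQ$ divides none of them. For square-free $d$ coprime to $2TQ$, divisibility by $d$ puts $M$ in one reduced class modulo $4d$. The number of such $M$ is $X_0/\varphi(d)+E_d$, where $X_0=\frac12\int_{X/2}^Xdy/\log y$. The Bombieri--Vinogradov theorem \cite[Theorem 17.1]{IK} gives
\[
\sum_{d\le X^{1/3}}|E_d|\ll X/(\log X)^3.
\]
This is uniform in $T$ and $Q$, since that theorem takes the maximum over reduced classes. The sieve has dimension one. By the fundamental lemma \cite[Lemma 6.3]{IK}, if $\delta$ is a small absolute constant, the number of survivors is at least
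\[
\frac{X_0}2\prod_{2<\ell<X^\delta}\Big(1-\frac1{\ell-1}\Big)-\sum_{d\le X^{1/3}}|E_d|\gg\frac X{(\log X)^2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:exceptional}]
The large sieve \cite[Theorem 7.13]{IK} gives
\[
\sum_{m\le Z}\ \sum_{\chi\bmod m\text{ primitive}}\Big|\sum_{j\le W}c_j\chi(j)\Big|^2\le(Z^2+W)\sum_{j\le W}|c_j|^2.
\]
Let $k$ be the least integer with $Y^k\ge X^{10}$, so $Y^k\le X^{11}$. Take $Z=X^5$ and $W=Y^k$, and let $c_j$ count the ways to write $j$ as an ordered product of $k$ elements of $\PP$. Then $\sum c_j^2\le k!|\PP|^k$. The character $\leg\cdot m$ is primitive for odd square-free $m$. So the number $E$ of exceptional integers satisfies
\[
E\,(2^{-r_0}|\PP|)^{2k}\le2Y^kk!|\PP|^k,\qquad\text{whence}\qquad E\le2\Big(\frac{4^{r_0}kY}{|\PP|}\Big)^k.
\]
The expression in the last bracket is $O(k\log Y)=O(\log X)$, so it is at most $Y^{2/B}$ for large $X$. Thus $E\le2X^{22/B}=2X^{\delta/2}$.
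\end{proof}

\subsection{Embedding two binary forms}

\begin{proof}[Proof of Lemma~\ref{lem:embedding}]
Choose $\beta$ with $\beta^2\equiv-D\bmod nM$. Let $\Gamma$ be the orthogonal sum of the lattices with Gram matrices
\[
\begin{pmatrix}n&\beta\\\beta&(\beta^2+D)/n\end{pmatrix},\qquad
\begin{pmatrix}M&\beta\\\beta&(\beta^2+D)/M\end{pmatrix}.
\]
Both have determinant $D$, so it suffices to embed $\Gamma$ isometrically in $\Z^4$.

The Hilbert symbol $(-D,-nM)_v$ is $-1$ for $v=2,\infty$. It is $1$ at every odd prime other than $D$, and hence also at $D$ by the product formula. So the quaternion algebra $(-D,-nM)$ over $\Q$ is Hamilton's, and the diagonal form $(1,D,nM,DnM)$ is rationally a sum of four squares. This remains true after scaling by $n$, since $n$ is the norm of a quaternion. The scaled form is equivalent to $(n,nD,M,MD)$, which is the form on $\Gamma\otimes\Q$. We may therefore regard $\Gamma$ as a lattice in the standard space $\Q^4$.

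Let $*$ denote the dual lattice, and put $\Gamma_1=\Gamma+(\Gamma^*\cap\Z^4)$. Since $\Gamma\subset\Gamma^*$, we have
\[
\Gamma_1^*=\Gamma^*\cap(\Gamma+\Z^4)=\Gamma_1.
\]
A positive definite unimodular lattice of rank $4$ is isometric to $\Z^4$ \cite[Chapter II]{MH}, and $\Gamma\subset\Gamma_1$.
\end{proof}

\section{Lifting Residue Classes}\label{sec:finite}

In this section, we prove Proposition~\ref{prop:main} in the finite case. We begin with three standard facts. A lattice is \emph{$R$-spread} for a Euclidean norm $\n\cdot$ if it has no non-zero vector with $\n v<1/R$.

\begin{lemma}\label{lem:list}
Let $d\le8$ and $R\ge1$. Given a full rank lattice $\Lambda\subset\Z^d$, a Euclidean norm and $y\in\R^d$, we can compute a list of $O(R^d)$ points of $\Lambda$, in time polynomial in $R$ and the input size, with the following property. If $\Lambda$ is $R$-spread, the list contains every $v\in\Lambda$ with $\n{v-y}\le1$.
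\end{lemma}

\begin{proof}
An LLL-reduced basis $b_1,\ldots,b_d$ has $\prod\n{b_i}\ll\operatorname{covol}(\Lambda)$ \cite{LLL}. By Cramer's rule, $|c_j|\n{b_j}\ll\n{\sum c_ib_i}$ for all real $c_i$. So it suffices to list the points whose coordinates are within $O(R)$ of those of $y$.
\end{proof}

The proof works equally well if the norm is known only up to a factor $2$, and $y$ only up to an error of norm $1$. Rational approximations of real data are therefore enough.

\begin{lemma}\label{lem:norm}
Let $\Pi'\subset\OO$ have rank $2$ and determinant $D$, and let $M\nmid2D$ be prime. If $\Pi'$ has an element of norm $M$, then one can be found in expected polynomial time.
\end{lemma}

\begin{proof}
Such an element lies on one of the two isotropic lines in $\Pi'/M\Pi'$. All norms in the preimage of this line are divisible by $M$, so a shortest non-zero vector of the preimage has norm $M$.
\end{proof}

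Let $f$ be an odd prime, and identify $\OO/f\OO$ with $M_2(\F_f)$. If $f$ divides $\N(a)$ exactly once, then $a$ has rank one modulo $f$, and $\ker a$ is a line in $\F_f^2$. The next lemma is a form of metacommutation, compare \cite{CK}.

\begin{lemma}\label{lem:kernel}
Let $a,b,w\in\OO$ with $\N(a)=\N(b)=f$. Then $awb^{-1}\in\OO$ if and only if $w(\ker b)\subset\ker a$. This is one linear condition on $w\bmod f$. Every line is the kernel of exactly $8$ elements of norm $f$.
\end{lemma}

\begin{proof}
We have $awb^{-1}=aw\bar b/f$, and the image of $\bar b$ modulo $f$ is $\ker b$. This proves the first two claims. Taking $w=1$, we see that elements of norm $f$ with the same kernel differ by a unit. There are $8(f+1)$ such elements by Jacobi's theorem, and there are $f+1$ lines.
\end{proof}

In this section and the next, $T$ is the least power of $p$ with $T\ge q^3$, and
\[
X=q^2/4,\qquad Y=(\log X)^B,\qquad R=Y^{12}.
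\]
Note that $L\le Y\le L^{O(1)}$. A rank $2$ sublattice of $\OO$ of determinant at most $Y$ has a basis of elements of norm at most $2Y$. Hence there are $O(Y^8)$ frames of determinant at most $Y$, and we can list them.

On input $x\in G$, the algorithm performs the following steps. It fails if they produce nothing.

\begin{enumerate}
\item Choose a random frame $(\Pi,\Pi')$ of determinant $D\le Y$, and a random $t\in\Pi/q\Pi$ with $\N(t)=1$. (There are $q\pm1$ such $t$.)

\item Apply Lemma~\ref{lem:list} with centre $0$ to
\[
\Lambda(x,t)=\{(a,b)\in\OO^2:at\equiv xb\bmod q\},
\]
with $\n{(a,b)}^2=(\N(a)+\N(b))/2q$. Keep the pairs for which $\N(a)=\N(b)=f$ is a prime in $(q/2,q)$ and $a\Pi b^{-1}\not\subset\OO$.

\item For each pair kept, put $Q=qf$. Use Lemma~\ref{lem:list} to look for the $w\in\Pi$ with $|w|\le T$ and
\begin{equation}\label{eq:w}
w\equiv Tt\bmod q,\qquad awb^{-1}\in\OO,\qquad\N(w)\equiv T^2\bmod Q^2.
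\end{equation}

\item For each $w$ found, test whether $M=(T^2-\N(w))/4Q^2$ is a prime in $(X/2,X]$. If so, use Lemma~\ref{lem:norm} to look for $w'\in\Pi'$ of norm $M$. If there is one, return
\[
\gamma=a(w+2Qw')b^{-1}.
\]
\end{enumerate}

We spell out step (3). The second condition in \eqref{eq:w} defines a line in $\Pi/f\Pi$, which has at most two points of norm $T^2$. So $w$ lies in one of at most two computable classes modulo $Q\Pi$. Since $\N(w+Qu)\equiv\N(w)+2Q\ip{u,w}\bmod Q^2$, the solutions in each class form a coset of the lattice
\[
\Gamma(w)=\{Qu:u\in\Pi,\ \ip{u,w}\equiv0\bmod Q\}.
\]
We apply Lemma~\ref{lem:list} to each coset, with the norm $|\cdot|/T$.

The algorithm is efficient, and its output is a $T$-lift. Indeed, $\gamma\in\OO$ because $awb^{-1}\in\OO$ and $f\mid Q$. Orthogonality gives $\N(\gamma)=\N(w)+4Q^2M=T^2$. Finally, $\gamma b\equiv Tat\equiv Txb\bmod q$, and $b$ is invertible modulo $q$.

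To estimate the probability of success, fix a frame. A pair $(f,w)$ is \emph{good} if $f\in(q/2,q)$ is prime, $w\in\Pi$, and $(T^2-\N(w))/4Q^2$ is a prime in $(X/2,X]$ that is the norm of an element of $\Pi'$. A good pair is \emph{crowded} if $\Gamma(w)$ is not $R$-spread.

By a \emph{triple}, we mean $(t,a,b)$ with $t$ as in step (1), and with $a,b\in\OO$ of the same prime norm $f\in(q/2,q)$. It determines $x=atb^{-1}\in G$, and it is \emph{crowded} if $\Lambda(x,t)$ is not $R$-spread.

\begin{lemma}\label{lem:pairs}
The number of crowded good pairs is $O(q^3/R)$.
\end{lemma}

\begin{lemma}\label{lem:triples}
The number of crowded triples is $O(Y^3q^4/R^4)$.
\end{lemma}

We postpone the proofs to Sections~\ref{sec:pairs} and~\ref{sec:triples}.

\begin{proof}[Proof of Proposition~\ref{prop:main} in the finite case]
Apply Proposition~\ref{prop:frames} for each of the $\gg q/L$ primes $f\in(q/2,q)$. By the pigeon-hole principle, some frame has
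\begin{equation}\label{eq:good}
\gg q^3L^{-3}Y^{-8}\ge q^3Y^{-11}
\end{equation}
good pairs. We fix this frame. By Lemma~\ref{lem:pairs}, at least half of these pairs are not crowded.

Let $(f,w)$ be one of them. As $f\nmid D$, the plane $\Pi/f\Pi$ embeds in $\OO/f\OO$, and $w$ is invertible modulo $f$. Pick $w_1\in\Pi$ independent of $w$ modulo $f$. Choose $b$ of norm $f$ whose kernel is not an eigenline of the non-scalar matrix $w^{-1}w_1$. Then choose $a$ of norm $f$ with $\ker a=w(\ker b)$. By Lemma~\ref{lem:kernel}, there are $\gg q$ choices, and they satisfy $awb^{-1}\in\OO$ and $aw_1b^{-1}\notin\OO$. With $t=T^{-1}w\bmod q$, we get a triple $(t,a,b)$ for which $w$ satisfies \eqref{eq:w}.

A given triple arises from $O(R^2)$ pairs $(f,w)$, since each such $w$ appears in the lists of step (3). So we obtain $\gg q^4Y^{-11}R^{-2}$ distinct triples. By Lemma~\ref{lem:triples}, at least half of them are not crowded.

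Suppose that $(t,a,b)$ is one of the latter, that the input is $x=atb^{-1}$, and that step (1) chooses our frame and this $t$. Then step (2) finds $(a,b)$, step (3) finds $w$, and the algorithm succeeds. A given $(x,t)$ arises from $O(R^8)$ such triples, since each $(a,b)$ appears in the list of step (2). There are $O(q^4)$ pairs $(x,t)$ and $O(Y^8)$ frames. Hence the probability of success is $\gg Y^{-19}R^{-10}$.
\end{proof}

\subsection{Counting crowded pairs}\label{sec:pairs}

The following lemma applies to both $Q=qf$ and $Q=f$.

\begin{lemma}\label{lem:lines}
Let $u\in\Pi$ be primitive. The $w\in\Pi$ with $\N(w)\equiv T^2\bmod Q^2$ and $\ip{u,w}\equiv0\bmod Q$ lie in at most four cosets of $\Z Qu+Q^2\Pi$. Each coset lies on lines parallel to $u$ that are at least $Q^2/|u|$ apart, and its points on each line are $Q|u|$ apart.
\end{lemma}

\begin{proof}
For each prime $\ell\mid Q$, the form on $\Pi/\ell\Pi$ is non-degenerate. So $w\bmod\ell$ lies on the line orthogonal to $u$, and the norm condition leaves at most two points. In each of the resulting classes modulo $Q\Pi$, the solutions form a coset of $\Gamma(w)$. This lattice contains $\Z Qu+Q^2\Pi$, and both have index $Q^3$ in $\Pi$, so they are equal. For the last claim, extend $u$ to a basis of $\Pi$ and use $D\ge1$.
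\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:pairs}]
Fix $f$. If $(f,w)$ is crowded, there is $0\ne u\in\Pi$ with $\ip{u,w}\equiv0\bmod Q$ and $|u|<T/QR\ll q/R$. Since $|u|<f$, we may take $u$ primitive. By Lemma~\ref{lem:lines}, the number of $w$ with $|w|\le T$ belonging to a given $u$ is
\[
\ll\Big(1+\frac{T|u|}{Q^2}\Big)\Big(1+\frac T{Q|u|}\Big)\ll\frac q{|u|}.
\]
The points of $\Pi$ are at least $1$ apart, so $\sum_{0<|u|\le U}1/|u|\ll U$. This gives $O(q^2/R)$ pairs for each $f$.
\end{proof}

\subsection{Counting crowded triples}\label{sec:triples}

Let $\alpha,\beta$ be a basis of $\Pi$, and put
\[
\omega=\alpha\bar\beta-\ip{\alpha,\beta},\qquad\omega'=\bar\beta\alpha-\ip{\alpha,\beta}.
\]
These are pure quaternions in $\OO$ of norm $D$. Checking on $\alpha$ and $\beta$, we find that
\begin{equation}\label{eq:omega}
\omega t=t\omega'\qquad\text{for all $t\in\Pi$}.
\end{equation}
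We say that $u,v\in\OO$ are \emph{matched} if $\N(u)=\N(v)$, $\re u=\re v$ and $\ip{u,\omega}=\ip{v,\omega'}$. In this case, $|u\times\omega|=|v\times\omega'|$.

\begin{lemma}\label{lem:matched}
For $U,V\ge1$, the number of matched pairs with $|u|\le U$ and $|u\times\omega|\le V$ is $O(Y^{1/2}U^2V^2\log2V)$.
\end{lemma}

\begin{proof}
The pair is determined by $\re u$, $\ip{u,\omega}$, $u\times\omega$ and $v\times\omega'$. There are $O(Y^{1/2}U^2)$ choices for the first two. The last two have equal length, and lie in the planar lattices $\Z^3\cap\omega^\perp$ and $\Z^3\cap\omega'^\perp$. By the Cauchy--Schwarz inequality, it is enough to show that either lattice has $O(V^2\log2V)$ pairs $y_1,y_2$ with $|y_1|=|y_2|\le V$.

There are $O(V^2)$ pairs with $y_1=\pm y_2$. Otherwise, $y_1+y_2$ and $y_1-y_2$ are non-zero multiples of orthogonal primitive vectors $d$ and $d'$, which determine each other up to sign. The number of such pairs is
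\[
\ll\sum_{|d|,|d'|\le2V}\frac{V^2}{|d||d'|}\ll\sum_{|d|\le2V}\frac{V^2}{|d|^2}\ll V^2\log2V.\qedhere
\]
\end{proof}

We also use the following identity. If $\N(x)=\N(t)=1$, $u=\overline{a'}a$ and $v=\overline{b'}b$, then
\begin{equation}\label{eq:identity}
ut-tv=\overline{a'}(at-xb)+t\,\overline{(a't-xb')}\,xb.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:triples}]
Let $(t,a,b)$ be crowded, and take $0\ne(a',b')\in\Lambda(x,t)$ with $\N(a')+\N(b')<2q/R^2$. The two norms are congruent modulo $q$, so they are equal to some $1\le f'<q/R^2$. Put $u=\overline{a'}a$ and $v=\overline{b'}b$. Then $\N(u)=\N(v)=ff'$, and $|u|\le q/R$.

By \eqref{eq:identity} and \eqref{eq:omega}, conjugation by $t$ takes $(u,\omega)$ to $(v,\omega')$ modulo $q$. Thus $\re u\equiv\re v$ and $\ip{u,\omega}\equiv\ip{v,\omega'}\bmod q$. All four numbers are at most $Y^{1/2}q/R<q/2$ in absolute value, so $u$ and $v$ are matched.

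We count the triples that give a fixed $(u,v)$. The prime $f$ is the largest prime factor of $\N(u)$. Modulo $f$, we have $\ker a=\ker u$ and $\ker b=\ker v$. So there are at most $64$ choices of $(a,b)$.

If $t_1$ and $t_2$ both occur, then $t_1t_2^{-1}$ commutes with $u$ and $\omega$ modulo $q$. Suppose that $u\times\omega\ne0$. As $|u\times\omega|<q$, the elements $u$ and $\omega$ do not commute modulo $q$. The centralizer of a non-scalar $2\times2$ matrix is commutative, so $t_1t_2^{-1}$ is a scalar, and $t_1=\pm t_2$. If $u\times\omega=0$, we use the trivial bound $q+1$ for the number of $t$.

Lemma~\ref{lem:matched}, with $U=q/R$ and with $V=Y^{1/2}U$ or $V=1$, now bounds the number of crowded triples by
\[
O\big(Y^{3/2}L\,q^4/R^4+Y^{1/2}q^3\big)=O(Y^3q^4/R^4).\qedhere
\]
\end{proof}

\section{Approximating Unit Quaternions}\label{sec:real}

We turn to the real case of Proposition~\ref{prop:main}. Congruences modulo $q$ become inequalities, and the modulus is now $Q=f$. The algorithm changes as follows.

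\begin{enumerate}
\item The element $t$ is uniformly random on the unit circle of the plane $\R\Pi$.

\item The lattice is $\OO^2$, with the norm
\[
\n{(a,b)}_{x,t}^2=\big(|b|^2+q^2|at-xb|^2\big)/2q.
\]
The rule for keeping a pair is unchanged.

\item We look for $w\in\Pi$ with $awb^{-1}\in\OO$, $\N(w)\equiv T^2\bmod f^2$ and $\n{w-Tt}_t\le1$, where
\[
\n z_t^2=\big(q^4\ip{z,t}^2+q^2|z|^2\big)/16T^2.
\]
The congruences again define at most two cosets of lattices $\Gamma(w)$.

\item We form $\gamma=a(w+2fw')b^{-1}$ as before. We compute $|\gamma/T-x|$ to precision $1/q$, and return $\gamma$ if the result is at most $5/q$.
\end{enumerate}

Any output is a $T$-lift. By the comment after Lemma~\ref{lem:list}, only $O(L)$ digits of $x$ and $t$ are needed.

Good pairs are defined as before, with $Q=f$. They satisfy
\begin{equation}\label{eq:annulus}
T^2-q^4\le\N(w)\le T^2,
\end{equation}
so $T-|w|\le T/q^2$. We say that $t$ is \emph{close} to $w$ if $\big|t-w/|w|\big|\le1/q$. In this case,
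\begin{equation}\label{eq:close}
|w-Tt|\le2T/q,\qquad|\ip{w-Tt,t}|\le2T/q^2,
\end{equation}
and hence $\n{w-Tt}_t\le1$.

A good pair is \emph{crowded} if $\Gamma(w)$ fails to be $R$-spread for $\n\cdot_t$ for some $t$ close to $w$. A triple $(t,a,b)$ is \emph{crowded} if $\OO^2$ fails to be $R$-spread for $\n\cdot_{x,t}$ for some $x\in G$ with $|x-atb^{-1}|\le1/q$. We measure sets of triples by the probability measure in $t$ and the counting measure in $(a,b)$.

\begin{lemma}\label{lem:realpairs}
The number of crowded good pairs is $O(q^3/R)$.
\end{lemma}

\begin{lemma}\label{lem:realtriples}
The set of crowded triples has measure $O(Y^3q^3/R^4)$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:main} in the real case]
As in \eqref{eq:good}, some frame has $\gg q^3Y^{-11}$ good pairs. By Lemma~\ref{lem:realpairs}, at least half of them are not crowded. For each of these, choose $(a,b)$ in $\gg q$ ways as in the finite case, and let $t$ range over the arc of points close to $w$. This arc has measure $\gg1/q$. Each triple is obtained $O(R^2)$ times, since the corresponding $w$ appear in the lists of step (3). So the triples obtained have measure $\gg q^3Y^{-11}R^{-2}$. By Lemma~\ref{lem:realtriples}, this remains true after we remove the crowded ones.

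Let $(t,a,b)$ be a remaining triple, and suppose that $|x-atb^{-1}|\le1/q$. Then $\n{(a,b)}_{x,t}\le1$. So if step (1) chooses our frame and this $t$, the algorithm finds $(a,b)$, $w$ and some $w'$. As $|2fw'|\le q^2\le T/q$, \eqref{eq:close} gives
\[
|\gamma/T-x|\le|(w+2fw')/T-t|+1/q\le4/q,
\]
and the algorithm succeeds. Each triple accounts for a set of $x$ of measure $\gg q^{-3}$, and each $(x,t)$ is counted $O(R^8)$ times. The probability of success is again $\gg Y^{-19}R^{-10}$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:realpairs}}

Fix $f$. If $(f,w)$ is crowded, there are $t$ close to $w$ and $0\ne u\in\Pi$ with
\[
\ip{u,w}\equiv0\bmod f,\qquad|u|\ll q/R,\qquad|\ip{u,t}|\ll1/R.
\]
We may take $u$ primitive. It follows that $|\ip{u,w}|\le T$. As in the proof of Lemma~\ref{lem:pairs}, it suffices to show that each $u$ accounts for $O(J)$ values of $w$, where $J=q/|u|\ge1$.

Write $w=(y_1,y_2)$ in orthonormal coordinates with the second axis along $u$. Then $|y_2|\le T/|u|$. We count the points with $y_1\ge0$ in one of the cosets of Lemma~\ref{lem:lines}; those with $y_1<0$ are treated in the same way. Put $A=T^2-y_1^2$. By \eqref{eq:annulus},
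\[
T(T-y_1)\le A\le y_2^2+q^4\le2T^2/|u|^2.
\]
The lines of the coset are at least $f^2/|u|$ apart, so only $O(J)$ of them are relevant. Number them $j=0,1,\ldots$ in decreasing order of $y_1\le T$. On line $j$, we have $A\ge Tjf^2/|u|\gg jJq^4$.

On this line, $y_2^2\in[A-q^4,A]$, so $|y_2|$ lies in an interval of length at most $\min(q^2,q^4/\sqrt A)$. Consecutive points are $f|u|\gg q^2/J$ apart. Hence line $0$ contributes $O(J)$ points, and line $j\ge1$ contributes $O(1+\sqrt{J/j})$. The total is $O(J)$.\qed

\subsection{Proof of Lemma~\ref{lem:realtriples}}

Let $(t,a,b)$ be crowded. There are $x\in G$ and $0\ne(a',b')\in\OO^2$ with
\[
|at-xb|\le q^{-1/2},\qquad|b'|<\sqrt{2q}/R,\qquad|a't-xb'|<\sqrt{2/q}/R.
\]
The last bound also holds for $\big||a'|-|b'|\big|$, so $|\N(a')-\N(b')|\le6/R^2<1$. The two norms are therefore equal to some $1\le f'<2q/R^2$.

Put $u=\overline{a'}a$ and $v=\overline{b'}b$, so $|u|=|v|\le2q/R$. By \eqref{eq:identity},
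\begin{equation}\label{eq:almost}
|t^{-1}ut-v|\le3/R.
\end{equation}
Together with \eqref{eq:omega}, this shows that the integers $\re u-\re v$ and $\ip{u,\omega}-\ip{v,\omega'}$ are at most $3Y^{1/2}/R<1$ in absolute value. So $u$ and $v$ are matched. As in the finite case, they leave at most $64$ choices for $(a,b)$.

Suppose that $t_1,t_2$ both satisfy \eqref{eq:almost}, and let $\theta$ be the angle between them. By \eqref{eq:omega}, $\tau=t_1t_2^{-1}$ commutes with $\omega$, so $\tau=\cos\theta\pm D^{-1/2}\omega\sin\theta$. Therefore
\[
2D^{-1/2}|\sin\theta|\,|u\times\omega|=|u\tau-\tau u|=|t_1^{-1}ut_1-t_2^{-1}ut_2|\le6/R.
\]
If $u\times\omega\ne0$, the possible $t$ thus have measure $O\big(Y^{1/2}/(R|u\times\omega|)\big)$.

We apply Lemma~\ref{lem:matched} with $U=2q/R$. The pairs with $V/2<|u\times\omega|\le V$ contribute $O(YU^2VL/R)$, and we sum this over powers of two $1\le V\le2Y^{1/2}U$. The pairs with $u\times\omega=0$ contribute $O(Y^{1/2}U^2)$. The total is $O(Y^3q^3/R^4)$.\qed

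\section{Lifting with Smaller Denominators}\label{sec:conditional}

In this section, we assume Conjecture~\ref{conj:BH} and prove Theorem~\ref{thm:conditional}. Instead of choosing $t$ at random, we first represent $x$ by a quaternion $e$ of norm about $q^{3/2}$. We then rotate a Gaussian integer of the same norm to $e$. This reduces the denominator $f$ from $q$ to $q^{3/4}$. The resulting diagonal problems are too special to be reached by Proposition~\ref{prop:frames}, which is why the conjecture is needed.

Put $H=q^{3/2}$ and $F=q^{3/4}$, and let $T$ now be the least power of $p$ with $T\ge100q^{11/4}$. As before, $Q=qf$ in the finite case and $Q=f$ in the real case. A pair $(z,f)$ with $z\in\Z[\ii]$ is \emph{admissible} if $h=\N(z)\in(H/2,H]$ and $f\in(F/2,F]$ are primes, and $h$ is a square modulo $Q$. Then $h\equiv1\pmod4$ and
\begin{equation}\label{eq:size}
T\sqrt h\ge70q^{7/2}\ge70q^2f^2.
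\end{equation}
An element $e\in\OO$ is \emph{useful} if $e=azb^{-1}$, where $(z,f)$ is admissible, $a,b\in\OO$ have norm $f$, and $\ker b$ is not an eigenline of $\ii$ modulo $f$.

\begin{lemma}\label{lem:diagonal}
Given an admissible pair, we can efficiently find $w\in\OO$ with $\N(w)=T^2$, such that $w\equiv\lambda z\bmod Q$ for some $\lambda\in\Z$, and $\ip{w,z}\ge T\sqrt h-16Q^2$.
\end{lemma}

\begin{lemma}\label{lem:useful}
There are at least $q^3L^{-O(1)}$ useful elements. We can efficiently decide whether a given $e$ is useful, and if so, find corresponding $z,f,a,b$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:conditional}]
In the finite case, we say that a useful $e$ \emph{belongs} to $x\in G$ if $e\bmod q$ is a scalar multiple of $x$. In the real case, we require $\big|x-e/|e|\big|\le1/q$. Each useful $e$ belongs to a set of $x$ of measure $\gg q^{-3}$. In the finite case, this is because $h$ is a square modulo $q$.

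Suppose that we know a useful $e$ belonging to $x$. Take $w$ from Lemma~\ref{lem:diagonal}, and put $\gamma=awb^{-1}$. Then $\gamma\in\OO$, since $w\equiv\lambda z\bmod f$ and $azb^{-1}\in\OO$. In the finite case, $\gamma\equiv\lambda e\bmod q$, so $\gamma$ or $-\gamma$ is a $T$-lift of $x$. In the real case, \eqref{eq:size} gives
\[
\Big|\frac\gamma T-\frac e{|e|}\Big|^2=2-\frac{2\ip{w,z}}{T\sqrt h}\le\frac{32f^2}{T\sqrt h}\le\frac1{q^2},
\]
so $\gamma$ is a $T$-lift.

It remains to find $e$. In the finite case, we use the lattice $\{e\in\OO:e\bmod q\in\F_qx\}$ with the norm $|e|/\sqrt H$. In the real case, we use $\OO$ with
\[
\n e^2=\big(|e|^2+q^2\operatorname{dist}(e,\R x)^2\big)/2H.
\]
In both cases, the covolume for this norm is $\asymp1$, and the elements belonging to $x$ lie in the unit ball. Let $\nu(x)$ be their number, and let $\rho(x)$ be the length of a shortest non-zero vector. By Lemma~\ref{lem:useful}, $\int\nu\ge L^{-C_0}$ for some constant $C_0$.

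The unit ball contains $O(\prod(1+1/\lambda_i))$ lattice points, where $\lambda_1,\ldots,\lambda_4$ are the successive minima. If $\lambda_4\le1$, this is $O(1)$ by Minkowski's second theorem. Hence $\nu\ll1+\rho^{-3}$ in all cases.

For $\delta\le1$, the set where $\rho\le\delta$ has measure $O(\delta^4)$. Indeed, in the finite case there are $O(\delta^4q^3)$ non-zero $e$ with $|e|\le\delta\sqrt H$, and each lies in the lattices of at most two $x$. In the real case, the measure is
\[
\ll\sum_{0<|e|\le\delta\sqrt{2H}}\Big(\frac{\delta\sqrt H}{q|e|}\Big)^3\ll\delta^4.
\]

Summing over dyadic ranges, we get $\int_{\rho<\delta}\nu\ll\delta$. Take $\delta=L^{-C_0-1}$. Then the set of $x$ with $\rho(x)\ge\delta$ and $\nu(x)\ge1$ has measure $\gg\delta^3L^{-C_0}$. For these $x$, Lemmata~\ref{lem:list} and~\ref{lem:useful} find a useful $e$ belonging to $x$. In the real case, we try all useful elements on the list and test the output as in Section~\ref{sec:real}. Since $2\log_pT=\frac{11}2\log_pq+O(1)$, Lemma~\ref{lem:amplify} completes the proof.
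\end{proof}

\subsection{Proof of Lemma~\ref{lem:diagonal}}

We choose an even integer $n$ such that
\[
m=(T^2h-n^2)/Q^2
\]
is an integer congruent to $5$ modulo $8$. This holds on a computable class modulo $4Q^2$, because $h$ is a square modulo $Q^2$ and $h\equiv1\pmod4$. We may also require that $8Q^2\le T\sqrt h-n\le16Q^2$ and $h\nmid n$, as this interval contains two consecutive members of the class. By \eqref{eq:size}, $n>0$ and $m\ge8T\sqrt h\ge q^{7/2}$.

Since $\Z[\ii]/(\bar z)\cong\F_h$, there is an even $k_0\in[0,2h)$ with $\bar z\mid n+Qk_0\ii$. Note that $h\nmid k_0$. For $y\in\Z$, put $k=k_0+2hy$ and
\[
w_1=(n+Qk\ii)z/h\in\Z[\ii].
\]
Then $T^2-\N(w_1)=Q^2P(y)$, where
\[
P(y)=(m-k^2)/h=P(0)-4k_0y-4hy^2.
\]
Here $P(0)\in\Z$, because both $hP(0)$ and $Q^2P(0)$ are integers.

All values of $P$ are $1$ modulo $4$. Modulo any odd prime, $P$ is a non-zero polynomial and has at most two roots. So no prime divides all its values. Its discriminant $16m$ is not a square, and its coefficients are $q^{O(1)}$. Moreover, $P(y)>0$ for $1\le y\le q^{1/4}/4$.

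By Conjecture~\ref{conj:BH}, a random $y$ in this range makes $P(y)$ prime with probability at least $L^{-O(1)}$. We then find $w_2\in\Z[\ii]$ of norm $P(y)$ by Lemma~\ref{lem:norm}, and take $w=w_1+Qw_2\jj$. It satisfies $\N(w)=T^2$, $hw\equiv nz\bmod Q$ and $\ip{w,z}=n$.\qed

\subsection{Proof of Lemma~\ref{lem:useful}}

Let $\mathcal H$ be the set of primes $h\in(H/2,H]$ with $h\equiv1\pmod4$. In the finite case, we also require $\leg hq=1$. Then $|\mathcal H|\ge HL^{-O(1)}$. In the real case, this follows from the prime number theorem modulo $4$. In the finite case, it follows from Conjecture~\ref{conj:BH}, applied to the $(q-1)/2$ relevant progressions modulo $4q$.

Let $f$ run over the primes in $(F/2,F]$. The Cauchy--Schwarz and P\'olya--Vinogradov inequalities give
\[
\Big|\sum_{h\in\mathcal H}\sum_f\leg hf\Big|^2\le H\sum_{f_1,f_2}\sum_{j\le H}\leg j{f_1f_2}\ll H(HF+F^3L)\ll H^2FL.
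\]
So $\leg hf=1$ for about half of the pairs $(h,f)$, and there are at least $HFL^{-O(1)}$ admissible pairs. By Lemma~\ref{lem:kernel}, each extends in $\gg F$ ways to a tuple $(z,f,a,b)$ that defines a useful element. As $HF^2=q^3$, it remains to show that each $e$ comes from $O(1)$ tuples, and that these can be listed.

Given $e$ of prime norm $h\equiv1\pmod4$, there are $8$ choices for $z$, which we can compute. Then $b$ lies in the lattice
\[
\{b'\in\OO:eb'z^{-1}\in\OO\},
\]
and it determines $f$ and $a$. We claim that if a tuple $(z,f,a,b)$ exists, then this lattice has no non-zero $b'$ with $\N(b')<F/2$. The lattice is then $2$-spread for the norm $|\cdot|/\sqrt F$, and Lemma~\ref{lem:list} finishes the proof.

Suppose that $b'$ is such an element. Put $a'=eb'z^{-1}$, and write $v=\overline{b'}b=v_1+v_2\jj$ with $v_1,v_2\in\Z[\ii]$. Then
\[
v_1+(z/\bar z)v_2\jj=zvz^{-1}=\overline{a'}a\in\OO,
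\]
so $\bar z\mid v_2$. But $\N(v)<F^2/2<h$, so $v_2=0$, and $v$ commutes with $\ii$. Since $0<\N(b')<f$, we have $\ker v=\ker b$ modulo $f$. Hence $\ker b$ is an eigenline of $\ii$, a contradiction.\qed

\end{document}
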